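\documentclass[12pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\negl}{\mathrm{negl}}
\newcommand{\err}{\mathrm{err}}

\title{Fast Convergence in Double Auctions\\ with Interdependent Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how quickly a double auction approaches the rational expectations outcome when values are interdependent. Interdependence adds a force that private-value markets lack: a trader learns about her own value from being marginal, and what she learns depends on everybody's strategy. We consider the model of Reny and Perry (2006) with $n$ traders, whose bids are continuous or lie on a grid of mesh at most $1/n$. Every equilibrium either has a bounded expected number of trades, or loses a fraction $O(1/n^2)$ of the gains from trade and sets a price within $O(n^{-1/2})$ of the fully revealing one. Equilibria may be mixed, asymmetric and non-monotone. In large markets with continuous bids, every symmetric equilibrium with some trade is of the second kind. In large markets with a grid, an equilibrium of the second kind exists.
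\end{abstract}

\section{Introduction}

Many exchanges open and close with a double auction. Buyers and sellers submit limit orders, and all trades take place at a single price that clears the book. This price has two jobs. It should move the asset to those who value it most, and it should reflect what the traders collectively know. In a rational expectations equilibrium it does both, but that concept assumes that traders take the price as given. Real traders can move it.

When values are private, it is well understood that this matters little. Rustichini, Satterthwaite and Williams (1994) showed that strategic behavior destroys only a fraction $O(1/n^2)$ of the gains from trade, which explains why quite small markets perform well. Their argument compares each bid with the bidder's value. When values are interdependent there is no such anchor. A trader must estimate her value from the event that her order is marginal, and the meaning of that event is itself an equilibrium object. To our knowledge, it has remained open whether the private-value rate survives.

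We show that it does. In our model an unknown state affects everybody's value, and each trader observes a signal that is informative about the state and also shifts her own value. There are constants $K$ and $C$, independent of market size, with the following property. In every equilibrium with at least $K$ expected trades, the \emph{total} expected loss of surplus is at most $C/n$, and the mean squared distance between the price and the rational expectations price is at most $C/n$ (Theorem~\ref{thm:main}). Gains from trade are of order $n$, so the relative loss is $O(1/n^2)$. Some condition on trade is needed, because there is always an equilibrium without trade. For symmetric equilibria with continuous bids, any positive amount of trade suffices in large markets (Theorem~\ref{thm:thin}).

The proof begins by viewing a bid as a stopping rule. A trader watches a hypothetical price rise and decides when to drop out. A higher signal reweights the states, and we show that this is at least as favorable as putting more weight on later gains. A higher signal therefore leads to later stopping \emph{whatever the others do}, up to an error caused by price impact. The same comparison shows that a market with many trades must be thick: at no price is supply likely to match demand almost exactly.

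The rate comes from a feedback between prices and sorting. If neighboring bids are close to each other, price impact is small and bids are well sorted by signal. If bids are well sorted, neighboring bids come from similar traders and are close to each other. This loop is a contraction, and it drives both errors down to order $1/n$.

Section~\ref{sec:model} describes the model. Section~\ref{sec:main} proves convergence and then the rate. Section~\ref{sec:discussion} discusses thin markets, existence, and what remains open.

\subsection{Literature Review}

The literature on rates of convergence concerns mostly private values. Rustichini, Satterthwaite and Williams (1994) treat symmetric equilibria with independent values, and Satterthwaite and Williams (2002) show that no mechanism improves on their rate in the worst case. Cripps and Swinkels (2006) allow correlation and asymmetry, and obtain the rate $n^{-2+\epsilon}$ for all nontrivial equilibria. We follow their plan of first showing that the market is thick and then improving a crude bound. Jackson and Swinkels (2005) and Fudenberg, Mobius and Szeidl (2007) prove existence with private values. We borrow from the former the device of perturbing the game to force trade.

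Our model is that of Reny and Perry (2006). They show that, generically, a large auction with a fine grid has \emph{some} monotone equilibrium close to the rational expectations outcome. Barelli and Govindan (2024) shorten the proof and weaken the assumptions. Closest to us is a working paper by Kazumori. Its abstract announces that every nontrivial equilibrium converges as the market grows and the grid shrinks, and that with continuous bids a monotone equilibrium exists whose price is asymptotically normal. We have seen only the abstract, and we use none of its results. We claim no priority for convergence as such; our contribution is the bound on every equilibrium of a finite market. Satterthwaite, Williams and Zachariadis (2022) derive rates with correlated private values. Their working paper versions also cover interdependent values, for a class of simple equilibria and partly by numerical methods. Kojima and Yamashita (2017) obtain asymptotic efficiency with a different mechanism.

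Information aggregation in one-sided auctions is studied by Wilson (1977), Milgrom (1981), and Pesendorfer and Swinkels (1997). Our treatment of ties adapts the winner's and loser's curse argument of the last paper. Finally, the summation by parts in Lemma~\ref{lem:stop} is the interval dominance argument of Quah and Strulovici (2009), which we extend to handle price impact.

\section{Model}\label{sec:model}

There are $n$ risk-neutral traders. Of these, $m$ are sellers with one unit each and $n-m$ are buyers who want one unit each. We fix $\alpha_0>0$ and assume $\alpha_0\le m/n\le1-\alpha_0$. A state $\omega\in[0,1]$ is drawn from a density $g$. Given $\omega$, the signals $x_i\in[0,1]$ are independent with density $f(\cdot|\omega)$ and distribution $F(\cdot|\omega)$. Trader $i$ values a unit at $v(x_i,\omega)\in[0,1]$.

\begin{assumption}
\leavevmode
\begin{enumerate}
\item $g$ is continuous and positive.
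\item $f$ is positive and $C^1$, and $\partial_\omega\log f(x|\omega)$ is strictly increasing in $x$.
\item $v$ is $C^1$, with $\partial_xv>0$ and $\partial_\omega v\ge0$.
\end{enumerate}
\end{assumption}

For example, take $f(x|\omega)=1+\frac12(2x-1)(2\omega-1)$ and $v=\gamma x+(1-\gamma)\omega$, with an arbitrarily small private component $\gamma>0$.

Each trader submits a bid from the grid $\{0,\Delta,\dots,1\}$, or from $[0,1]$, in which case we write $\Delta=0$. The $m$ highest bidders end up holding the units, with ties broken uniformly at random. Let $B_j$ be the $j$-th highest bid. Trades take place at the price $p=kB_m+(1-k)B_{m+1}$, where $k\in[0,1]$. A buyer who buys earns $v-p$, and a seller who sells earns $p-v$. An equilibrium is a Bayes--Nash equilibrium in behavior strategies. It is \emph{symmetric} if all buyers use one strategy and all sellers use another.

We write $V$ for the expected number of trades. The \emph{loss} $\mathcal L$ is the expected difference between the sum of the $m$ highest values and the sum of the holders' values. The fully revealing rational expectations price is
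\[
p^*(\omega)=v(\xi(\omega),\omega),\qquad\text{where }F(\xi(\omega)|\omega)=1-m/n.
\]

The positive constants $c,C$ depend only on $g,f,v,\alpha_0$ and may change from line to line. We write $A\asymp B$ for $cB\le A\le CB$. Replacing signals, states, values and bids by one minus themselves exchanges buyers and sellers and preserves the assumptions. We call this \emph{reflection}.

\subsection{The Trader's Problem}

Fix a strategy profile. It is convenient to measure a bid by the expected number of bids below it. Let
\[
\tau^-(b)=\sum_l\Pr(b_l<b),\qquad\tau^+(b)=\sum_l\Pr(b_l\le b),\qquad I(b)=[\tau^-(b),\tau^+(b)].
\]
Trader $l$'s \emph{rank} $R_l$ is drawn uniformly from $I(b_l)$. We use this draw to break ties, so the $m$ highest ranks hold the units. By construction $\sum_l\Pr(R_l\le s)=s$ for $s\in[0,n]$. Hence $R_l$ has a density $\phi_l(s)$, with $\sum_l\phi_l(s)=1$, and a conditional density $\phi_l(s|\omega)\asymp\phi_l(s)$. The bid at rank $s$ is $\beta(s)=\inf\{b\ge0:\tau^+(b)\ge s\}$.

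Let $N(s)$ be the number of ranks above $s$, and let $\mu_s(\omega)=\E[N(s)|\omega]$. A subscript such as $N_{-i}$ means that the listed traders are left out. Let $Z$ be the $m$-th highest rank. Let $T_i^+,T_i,T_i^-$ be the $(m-1)$-th, $m$-th and $(m+1)$-th highest ranks among the traders other than $i$.

If trader $i$ deviates to $b$, she receives an independent rank $\rho_b$, uniform on $I(b)$. Her realized payoff is
\begin{equation}\label{eq:payoff}
u_i(x,b)=\big(v(x,\omega)-\beta(T_i)\big)\one\{T_i<\rho_b\}-
\begin{cases}
k\,\big|[\beta(T_i),\beta(T_i^+)]\cap(-\infty,b]\big|&\text{(buyer)},\\
(1-k)\big|[\beta(T_i^-),\beta(T_i)]\cap[b,\infty)\big|&\text{(seller)},
\end{cases}
\end{equation}
where $|\cdot|$ is length and, for a seller, we omit a term that does not depend on $b$. The first part is a price taker's payoff and the second is price impact. Her interim payoff is proportional to $U_i(x,b)=\E[f(x|\omega)u_i(x,b)]$. The pair $(x,b)$ is \emph{optimal for $i$} if $b$ maximizes $U_i(x,\cdot)$. We allow deviations outside $[0,1]$, on the extended grid if $\Delta>0$. This is harmless, since such bids do no better than $0$ or $1$.

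For $b'<b$, define
\begin{gather*}
Q_i(b)=\Pr(T_i<\rho_b),\qquad Q_i(b',b)=Q_i(b)-Q_i(b'),\qquad Q(b',b)=\Pr(\rho_{b'}<Z<\rho_b),\\
\kappa(s)=\Pr(|N(s)-m|\le1),\qquad
G(b',b)=\E\big|[b',b]\cap[B_{m+2},B_{m-1}]\big|=\int_{b'}^b\kappa(\tau^+(y))\,dy.
\end{gather*}
The market is thick when $\kappa$ is small. Moving from $b'$ to $b$ changes expected price impact by at most $G(b',b)$.

\section{Market thickness, sorting, and efficiency}\label{sec:main}

\subsection{Convergence}

We first compare two signals of the same trader. No assumption is made on the strategies of the others.

\begin{lemma}\label{lem:stop}
There is $\Delta_0>0$ such that the following holds for $\Delta\le\Delta_0$. Let $(x,b)$ be optimal for $i$ and let $x'>x$.
\begin{enumerate}
\item[(i)] For $b'<b$, we have $U_i(x',b)-U_i(x',b')\ge(x'-x)\big(cQ_i(b',b)-CG(b',b)\big)$.
\item[(ii)] If $i$ is a buyer, then $U_i(x',b)\ge c(x'-x)Q_i(b)$.
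\end{enumerate}
\end{lemma}

\begin{proof}
The likelihood ratio $\lambda(\omega)=f(x'|\omega)/f(x|\omega)$ is increasing, and $|\lambda-1|\le C(x'-x)$. Write $v=v(x,\omega)$. Let $\Lambda(y)=\sup\{\lambda(\omega'):v(x,\omega')\le y\}$, with $\Lambda(y)=\lambda(0)$ if the set is empty. Then $\Lambda$ is positive and nondecreasing. Moreover, $\lambda(\omega)-\Lambda(y)$ is nonnegative for $y<v$ and nonpositive for $y\ge v$.

Take admissible bids $b'=y_0<y_1<\dots<y_M=b$ in steps of at most $\Delta_0$, and let $\delta_j=u_i(x,y_j)-u_i(x,y_{j-1})$. Since $b$ is optimal, every tail sum of the numbers $\E[f(x|\omega)\delta_j]$ is nonnegative. Summation by parts gives $\sum_j\Lambda(y_j)\E[f(x|\omega)\delta_j]\ge0$. Using also $\partial_xv\ge c$, we obtain
\[
U_i(x',b)-U_i(x',b')\ge c(x'-x)Q_i(b',b)+\E\Big[f(x|\omega)\sum_j\big(\lambda-\Lambda(y_j)\big)\delta_j\Big].
\]
The first part of \eqref{eq:payoff} enters the sum only if $\rho_{b'}<T_i<\rho_b$. It then enters at a single index $j$, for which $y_{j-1}\le\beta(T_i)\le y_j$. Its contribution satisfies
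\[
(\lambda-\Lambda(y_j))(v-\beta(T_i))\ge(\lambda-\Lambda(y_j))(y_j-\beta(T_i))\ge-C(x'-x)\Delta_0,
\]
which the first term absorbs if $\Delta_0$ is small. Price impact contributes at least $-C(x'-x)G(b',b)$ in expectation. This proves (i).

For (ii), take $b'<0$, so that $U_i(x',b')=0$. If the buyer loses at $b$, every $\delta_j$ is zero. Otherwise let $j$ be as above; price impact is zero at earlier indices. If $y_j\ge v$, all impact terms have nonpositive weights $\lambda-\Lambda$, so they contribute a nonnegative amount. If $y_j<v$, the impact terms with positive weights have total length at most $v-\beta(T_i)$, and their weights are at most $\lambda-\Lambda(y_j)$. The first part then offsets them. In both cases the sum is at least $-C(x'-x)\Delta_0$.
\end{proof}

To compare different traders, we measure each against a price taker who faces the whole market. Let
\begin{align*}
W(x,b)&=\E\big[f(x|\omega)(v(x,\omega)-\beta(Z))\one\{Z<\rho_b\}\big],\\
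\Gamma_i(x,b)&=\E\big[f(x|\omega)(v(x,\omega)-b)\one\{T_i<\rho_b<Z\}\big].
\end{align*}
Note that $\{T_i<s<Z\}=\{N_{-i}(s)=m-1,\ R_i>s\}$. In particular, $|\Gamma_i(x,b)|\le C\,\E\kappa(\rho_b)$.

\begin{lemma}\label{lem:cross}
For $b'<b$,
\begin{equation}\label{eq:ghost}
U_i(x,b)-U_i(x,b')=W(x,b)-W(x,b')+\Gamma_i(x,b)-\Gamma_i(x,b')+O(G(b',b)).
\end{equation}
Suppose $\Delta\le\Delta_0$, $(x,b)$ is optimal for $i$, and $(x',b')$ is optimal for $j$, with $x<x'$ and $b'<b$. Then
\begin{equation}\label{eq:sort}
c(x'-x)\big(Q(b',b)-\E\kappa(\rho_{b'})\big)\le CG(b',b)+\sum_{l\in\{i,j\}}\big(|\Gamma_l(x',b)|+|\Gamma_l(x',b')|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $(v-\beta(T_i))\one\{T_i<\rho_b\}=(v-b)\one\{T_i<\rho_b\}+(b-\beta(T_i))^+$, and likewise with $Z$ in place of $T_i$. Since $T_i\le Z$, the first terms differ by the integrand of $\Gamma_i$. The second terms differ by $|[\beta(T_i),\beta(Z)]\cap(-\infty,b]|$, whose expected increment is at most $G(b',b)$. This proves \eqref{eq:ghost}.

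For \eqref{eq:sort}, start from $U_j(x',b)-U_j(x',b')\le0$. Use \eqref{eq:ghost} twice to replace $j$ by $i$. Then apply Lemma~\ref{lem:stop}(i) and $Q_i(b',b)\ge Q(b',b)-\E\kappa(\rho_{b'})$.
\end{proof}

Call a sequence of markets and strategy profiles \emph{active} if $V\to\infty$, $\Delta\to0$, and each trader's realized pair $(x_i,b_i)$ is optimal with probability $1-o(1)$, uniformly across traders. The slack in the last condition is used only for existence.

\begin{lemma}\label{lem:thick}
Along an active sequence, $\sup_s\kappa(s)\to0$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are a rank $s$ and a state $\omega$ with $\Pr(|N(s)-m|\le1\,|\,\omega)$ bounded away from zero. A sum of independent indicators with variance $\sigma^2$ takes any given value with probability at most $C/\sigma$. So the conditional variance of $N(s)$ is bounded, and by Chebyshev's inequality so is $|\mu_s(\omega)-m|$.

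Let $H=\{l:\Pr(R_l>s|\omega)>1/2\}$. Then $|H|=m+O(1)$, and the set of traders ranked above $s$ differs from $H$ by $O(1)$ traders in expectation. This holds in every state, because likelihood ratios are bounded. That set and the set of holders are nested, so the set of holders also differs from $H$ by $O(1)$ traders in expectation.

Since $V\to\infty$, the number of buyers in $H$ and the number of sellers outside $H$ both diverge. Hence some buyer $i$ and some seller $j$ trade with probability $1-o(1)$. Their ex ante payoffs add up to $\E[v(x_i,\omega)-v(x_j,\omega)]+o(1)=o(1)$. The seller's payoff is at least $-o(1)$. The buyer has an optimal pair $(x,b)$ with $x\le1/4$ and $Q_i(b)\ge1/2$, so by Lemma~\ref{lem:stop}(ii) her payoff is at least $c-o(1)$. This is a contradiction.
\end{proof}

Intuitively, two traders who trade regardless of their signals create no surplus, yet they must earn information rents.

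Let $\bar F$ be the ex ante distribution of a signal, with density $\bar f$. Let $x^*(s)=\bar F^{-1}(s/n)$ be the signal that would have rank $s$ if bids were perfectly sorted.

\begin{proposition}\label{prop:coarse}
The following hold along an active sequence.
\begin{enumerate}
\item[(i)] Suppose $\mu_{s_n}(\omega_n)=m+o(n)$. Then the expected number of traders for whom exactly one of $R_l>s_n$ and $x_l>x^*(s_n)$ holds is $o(n)$.
\item[(ii)] $\mathcal L=o(n)$, $V=m(n-m)/n+o(n)$, and $p-p^*(\omega)\to0$ in probability.
\end{enumerate}
\end{proposition}

\begin{proof}
We pass to subsequences freely. Assume that $m/n\to\alpha$ and that the average law of $(x_l,R_l/n)$ converges weakly to $\nu$. The marginals of $\nu$ are $\bar F$ and the uniform distribution. Every point in its support is a limit of signals and scaled ranks of optimal pairs. Given $\omega$, $Z/n$ converges in probability to the unique solution $\zeta(\omega)$ of
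\[
\int\one\{s>\zeta\}\,\frac{f(x|\omega)}{\bar f(x)}\,d\nu(x,s)=\alpha,
\]
and $\zeta$ is continuous. Fix $z$ in the range of $\zeta$. Let $b_n=\beta(nz)$, and assume $I(b_n)/n\to[z^-,z^+]$.

\emph{Step 1: $\zeta$ is nondecreasing.} Let $(x,s)$ and $(x',s')$ lie in the support of $\nu$, with $s'<z<s$ and $x<x'$. Suppose they are limits of optimal pairs with different bids $b>b'$. Then $Q(b',b)$ stays away from zero, because $\zeta(\omega)$ is close to $z$ with positive probability. By Lemma~\ref{lem:thick} this contradicts \eqref{eq:sort}. So both pairs use the bid $b_n$, and $z^-\le s'<z<s\le z^+$.

Consider $\nu(s>z\,|\,x)$ as a function of $x$. If $z\notin(z^-,z^+)$, it is therefore a threshold function. If $z\in(z^-,z^+)$, recall that signal and rank are independent among those who bid $b_n$. In the limit their signals must lie above all signals ranked below $z^-$ and below all signals ranked above $z^+$. The function then equals zero, then a constant, then one. In both cases it is nondecreasing, so the mass ranked above $z$ is nondecreasing in $\omega$. This holds for each $z$ in the range, which proves the step.

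\emph{Step 2: $z\notin(z^-,z^+)$.} Suppose otherwise. Then $b_n\to b$ is optimal, for some traders, at signals converging to two limits $x<x'$. Let $b_n^\pm=b_n\pm\Delta$ on a grid, and $b_n^\pm=b_n\pm1/n$ otherwise. Let $\psi^-$ and $\psi^+$ be weak $L^2$ limits of $\Pr(\rho_{b_n^-}<Z<\rho_{b_n}|\omega)$ and $\Pr(\rho_{b_n}<Z<\rho_{b_n^+}|\omega)$. By optimality, \eqref{eq:ghost} and Lemma~\ref{lem:thick},
\[
\E[f(x|\omega)\psi^-(\omega)(v(x,\omega)-b)]\ge0\ge\E[f(x'|\omega)\psi^+(\omega)(v(x',\omega)-b)].
\]
Now $\psi^+=0$ where $\zeta\le z^-$, and $\psi^-=0$ where $\zeta\ge z^+$. On the remaining set of states, which is open and nonempty, $\psi^+=1-\psi^-=(\zeta-z^-)/(z^+-z^-)$. By Step 1, the weight $f(x'|\cdot)\psi^+$ dominates $f(x|\cdot)\psi^-$ in likelihood ratio. Since $v(x',\cdot)>v(x,\cdot)$, the two inequalities are incompatible.

\emph{Step 3: conclusion.} For every $z$ in the range of $\zeta$, we have shown that $s>z$ if and only if $x>\bar F^{-1}(z)$, $\nu$-almost surely. This gives (i) and the claims on $\mathcal L$ and $V$. It also shows that $\zeta=\bar F\circ\xi$, which is strictly increasing; here $\xi$ and $p^*$ are taken at the limit ratio $\alpha$.

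Take $\omega_0\in(0,1)$ and $z=\zeta(\omega_0)$. There are optimal pairs with scaled rank tending to $z$ and signal tending to $\xi(\omega_0)$. For small $\epsilon>0$, their deviation to $\beta(n(z+\epsilon))$ changes the allocation, in the limit, on an interval of states above $\omega_0$. It is unprofitable, so \eqref{eq:ghost} gives $\liminf\beta(n(z+\epsilon))\ge p^*(\omega_0)$. Likewise $\limsup\beta(n(z-\epsilon))\le p^*(\omega_0)$. Continuity of $p^*$ completes the proof.
\end{proof}

\subsection{The rate of convergence}

Throughout this subsection we fix an active sequence of equilibria with $\Delta\le1/n$, and take $n$ large.

Let $J$ be the set of ranks with $\min_\omega|\mu_s(\omega)-m|\le n^{0.9}$. It is an interval, because $\mu_s(\omega)$ is continuous and $-\partial_s\mu_s(\omega)\asymp1$. Call a rank \emph{inner} if this minimum is at most $n^{0.65}$. Write $\negl$ for any quantity that is $O(e^{-n^{0.75}})$. By Hoeffding's inequality, $\Pr(Z\notin J)$ and $\Pr(T_i\notin J)$ are negligible. So is $\kappa(s)$ for $s$ outside $J$ or within bounded distance of its endpoints.

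For $s\in J$, let $\ell_s(\omega)=\Pr(N(s)=m|\omega)$ and $\pi(s)=\E\ell_s(\omega)$. The \emph{pivotal posterior} $\Pi_s$ is the law of $\omega$ given $N(s)=m$. Let $w(x,s)=\int v(x,\omega)\,d\Pi_s$. Call a function of $\omega$ a \emph{tilt} if it lies in $[c,C]$ and is $C$-Lipschitz. The next lemma is proved in Appendix~\ref{app:calc}.

\begin{lemma}\label{lem:post}
The following hold uniformly over $s\in J$.
\begin{enumerate}
\item[(i)] If $S$ is a set of at most two traders and $|j-m|\le1$, then $\Pr(N_{-S}(s)=j|\omega)/\ell_s(\omega)$ is a tilt.
\item[(ii)] There is a state $\hat\omega_s$ with $\int(\omega-\hat\omega_s)^2d\Pi_s\le C/n$.
\item[(iii)] For almost every $s$, $-C/n^2\le\partial_sw(x,s)\le C/n$ and $\partial_s\log\pi(s)=o(1)$.
\item[(iv)] If $s$ is inner, then $\pi(s)\ge e^{-n^{0.7}}$.
\end{enumerate}
\end{lemma}

By (ii), reweighting $\Pi_s$ by a tilt changes the mean of $v(x,\cdot)$ by only $O(1/n)$, since the change is a covariance of two Lipschitz functions. All traders therefore draw almost the same inference from being marginal.

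Specifically, the conditional density of $T_i$ is $\sum_{l\ne i}\phi_l(s|\omega)\Pr(N_{-il}(s)=m-1|\omega)$. As functions of $\omega$, both $\phi_l(s|\omega)$ and $\Pr(R_l>s|\omega)$ are mixtures of the functions $f(x|\cdot)$, hence multiples of tilts. Let $h_i(s|x)$ be the density of $T_i$ given signal $x$. Then (i) gives, on $J$,
\begin{equation}\label{eq:density}
h_i(s|x)\asymp\pi(s)(1-\phi_i(s)),\qquad\E[v(x,\omega)\,|\,x,\,T_i=s]=w(x,s)+O(1/n).
\end{equation}
In the same way, the conditional density of $Z$ is $\asymp\ell_s(\omega)$, we have $\kappa\asymp\pi$ on $J$, and
\begin{equation}\label{eq:gamma}
|\Gamma_l(x,b)|\le C\,\E\big[\kappa(\rho_b)\big(|w(x,\rho_b)-b|+1/n\big);\ \rho_b\in J\big]+\negl.
\end{equation}
Recall also that $\phi_i$ integrates to one over $[0,n]$.

\begin{lemma}\label{lem:ties}
There is a constant $C_0$ such that $|I(b)|\le C_0$ whenever $I(b)$ contains an inner rank.
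\end{lemma}

\begin{proof}
Assume $|I(b)|\ge4$, and let $b$ be optimal for trader $i$ at signals $x<x'$. Put $b^\pm=b\pm\Delta$ on a grid and $b^\pm=b\pm e^{-n}$ otherwise. Define
\[
a^-(s)=\Pr(\rho_{b^-}<s<\rho_b),\qquad a^+(s)=\Pr(\rho_b<s<\rho_{b^+}),
\]
and let $A^\pm$ be the corresponding events with $T_i$ in place of $s$. On $I(b)$, the function $a^+=1-a^-$ rises linearly from zero to one. Below $I(b)$ we have $a^+=0$, and above it $a^-=0$. So $a^+/a^-$ is nondecreasing.

Near the inner rank there is an interval of length two on which $a^\pm\ge1/n$. By \eqref{eq:density} and Lemma~\ref{lem:post}, $\Pr(A^\pm)\ge(c/n)e^{-n^{0.7}}$, so negligible terms can be ignored. On a grid, $G(b^-,b)=\Delta\kappa(\tau^-(b))\le(C/n)\Pr(A^-)+\negl$, because $a^-\ge1/2$ on the first two units of $I(b)$. The analogous bound holds for $G(b,b^+)$. Without a grid both terms are negligible. Optimality of $b$ therefore gives
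\[
\E[v(x,\omega)\,|\,x,A^-]\ge b-C/n,\qquad\E[v(x',\omega)\,|\,x',A^+]\le b+C/n.
\]
By the monotone likelihood ratio property, the first inequality implies
\[
\E[v(x',\omega)\,|\,x',A^-]\ge b+c(x'-x)-C/n.
\]
Up to $O(1/n)$, the two expectations conditional on $x'$ are averages of $w(x',s)$ over $J$ with weights $a^\pm(s)h_i(s|x')$. By Lemma~\ref{lem:post}(iii), $w(x',\cdot)$ is within $C/n$ of a nondecreasing function. So the average for $A^+$ is at least the average for $A^-$ minus $C/n$, and $x'-x\le C/n$. Each trader thus bids $b$ with probability at most $C/n$.
\end{proof}

We now set up the feedback loop. Fix a large constant $L\ge4C_0+4$, to be chosen below. \emph{Until then, the constants $c,C$ do not depend on $L$.} Let
\[
\Phi(s)=\min\{\Pr(Z<s),\Pr(Z>s)\},\qquad D(s)=\beta(s+L)-\beta(s-L),
\]
with arguments truncated to $[0,n]$. We want to bound
\[
D^*=\sup_s\Phi(s)^{1/8}D(s).
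\]
The weight allows larger gaps between bids at ranks that rarely set the price. Define
\[
e(s)=\min\big\{1,\,(D^*+L/n)\Phi(s)^{-1/8}\big\},\qquad\err(s)=L/n+e(s)/L.
\]
Then $D\le e$ and $L/n\le e$. The \emph{core} is the set $\{\Phi\ge n^{-8}\}$, and $e=1$ off the core. By Hoeffding's inequality, every rank within bounded distance of the core is inner.

We record three facts. First, if $I$ is an interval of length between $L/4$ and $10L$, Lemma~\ref{lem:post}(iii) gives
\begin{equation}\label{eq:window}
\sup_I\kappa\le(C/L)\Pr(Z\in I)+\negl.
\end{equation}
Second, $\Phi\ge cL\pi$ at inner ranks, so $|\partial_s\log\Phi|\le C/L$ there. Hence $e(s)\asymp e(s')$ whenever $|s-s'|\le10L$. Third, for every interval $I$ containing $z$,
\begin{equation}\label{eq:average}
\E[e(Z);\,Z\in I]\le Ce(z)\Pr(Z\in I).
\end{equation}
This holds because the quantile of $Z$ is uniform, and the average of $u^{-1/8}$ over an interval containing $u_0$ is at most $\frac87u_0^{-1/8}$.

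These facts control price impact. If $\tau^-(b)-\tau^+(b')\ge L$, then
\begin{equation}\label{eq:impact}
G(b',b)\le(C/L)\,\E\big[e(Z);\ \tau^+(b')<Z<\tau^-(b)\big]+\negl.
\end{equation}
Indeed, cut $[\tau^+(b'),\tau^-(b)]$ into pieces of length between $L/4$ and $L/2$. For any $s$ in a piece, the prices $y$ with $\tau^+(y)$ in that piece have measure at most $D(s)\le e(s)$. Now apply \eqref{eq:window} to each piece.

\begin{lemma}\label{lem:local}
Let $(x,b)$ be optimal for some trader, and let $t\in I(b)$ be within $10L$ of the core. Then
\[
\beta(t-L)-C\err(t)\le w(x,t)\le\beta(t+L)+C\err(t).
\]
Consequently, $|w(x,t)-b|\le Ce(t)$ for every optimal pair $(x,b)$ and every $t\in I(b)\cap J$.
\end{lemma}

\begin{proof}
Consider the deviation to $\beta(t+L)$. By Lemma~\ref{lem:ties}, it changes the allocation only if $T_i\in[t-C_0,t+L+C_0]$, and it surely does so if $T_i\in[t+C_0,t+L-C_0]$. By \eqref{eq:density}, the change has probability $\asymp L\pi(t)$. Conditional on it, the expected value is at least $w(x,t)-CL/n$, while $\beta(T_i)\le\beta(t+L)$. Price impact changes by at most $C\pi(t)D(t)$. The deviation is unprofitable, which gives the upper bound. The deviation to $\beta(t-L)$ gives the lower bound.

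The last claim follows near the core from $\beta(t-L)\le b\le\beta(t+L)$. Elsewhere it holds because $e=1$.
\end{proof}

The next lemma shows that small gaps imply good sorting. Its error is $e/L$ rather than $e$, and this gain produces the contraction.

\begin{lemma}\label{lem:sorted}
Let $z$ be within $3L$ of the core. Let $(x,b)$ be optimal for some trader, and let $t\in I(b)$. If $t\ge z$, then $x\ge x^*(z)-C\err(z)$. If $t\le z$, then $x\le x^*(z)+C\err(z)$.
\end{lemma}

\begin{proof}
We prove the first claim; the second follows by reflection. The expected number of ranks below $z-4L$ exceeds the expected number of signals below $x^*(z-5L)$. So some trader has an optimal pair $(x',b')$ with $x'\ge x^*(z-5L)$ and $\tau^-(b')\le z-4L$. Since $x^*$ is $(C/n)$-Lipschitz, it suffices to show that $x'-x\le Ce(z)/L$. Assume $x'>x$.

Put $z_1=z-2L$. By Lemma~\ref{lem:ties}, $\rho_{b'}\le z_1-L$ and $\rho_b\ge z_1+L$ surely. Write $Q=Q(b',b)$, and note that $Q\ge c\pi(z_1)$. We bound the terms of \eqref{eq:sort}.

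By \eqref{eq:window}, applied to $[\rho_{b'},\rho_{b'}+L]$, we have $\E\kappa(\rho_{b'})\le(C/L)Q+\negl$. By \eqref{eq:impact} and \eqref{eq:average}, $G(b',b)\le(C/L)e(z)Q+\negl$. Whenever the ranks are in $J$, Lemma~\ref{lem:local} gives
\[
|w(x',\rho_{b'})-b'|\le Ce(\rho_{b'}),\qquad|w(x',\rho_b)-b|\le C(x'-x)+Ce(\rho_b).
\]
Insert these in \eqref{eq:gamma}. Apply \eqref{eq:window} to $[\rho_{b'},\rho_{b'}+L]$ and to $[\rho_b-L,\rho_b]$, and then apply \eqref{eq:average}. Each $\Gamma$ term is at most $(C/L)(x'-x+e(z))Q+\negl$.

Dividing \eqref{eq:sort} by $Q$, and using Lemma~\ref{lem:post}(iv) for the negligible terms, we get
\[
(c-C/L)(x'-x)\le Ce(z)/L.
\]
For large $L$ this is the claim.
\end{proof}

\begin{lemma}\label{lem:close}
For a suitable constant $L$, we have $D^*\le C/n$. Moreover, for every $z$ in the core, $|\beta(z)-w(x^*(z),z)|\le C\err(z)$.
\end{lemma}

\begin{proof}
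Let $z$ be in the core. Almost every rank is used by an optimal pair, so we can choose such a rank $t\in[z+2L,z+2L+1]$. By Lemma~\ref{lem:sorted}, the pair's signal $x$ is within $C\err(z)$ of $x^*(z)$. Lemma~\ref{lem:local} and Lemma~\ref{lem:post}(iii) give
\[
\beta(z+L)\le\beta(t-L)\le w(x,t)+C\err(z)\le w(x^*(z),z)+C\err(z).
\]
Symmetrically, $\beta(z-L)\ge w(x^*(z),z)-C\err(z)$. This proves the second claim, and it shows that $D(z)\le C\err(z)$. Off the core, $\Phi^{1/8}D\le1/n$. Therefore
\[
D^*\le CL/n+(C/L)(D^*+L/n).
\]
We now fix $L$ so large that $C/L\le1/2$.
\end{proof}

\begin{theorem}\label{thm:main}
There are constants $K$ and $C$, depending only on $g,f,v,\alpha_0$, with the following property. For all $n$, $m$, $k$ and $0\le\Delta\le1/n$, every equilibrium with $V\ge K$ satisfies
\[
\mathcal L\le\frac Cn\qquad\text{and}\qquad\E\big[(p-p^*(\omega))^2\big]\le\frac Cn.
\]
\end{theorem}

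\begin{proof}
If no such constants existed, there would be a sequence of equilibria with $V\to\infty$ along which $n$ times one of the two quantities diverges. Such a sequence is active. So it suffices to prove the bounds along the sequence fixed above.

Let $X$ be the $m$-th highest signal, and let $\delta=Cn^{-1}\Phi(Z)^{-1/8}$. The event that $Z$ is off the core has probability $2n^{-8}$ and can be ignored. On its complement, Lemmas~\ref{lem:sorted} and \ref{lem:close} show that signals ranked at or above $Z$ are at least $x^*(Z)-\delta$. Signals ranked at or below $Z$ are at most $x^*(Z)+\delta$. Hence $|X-x^*(Z)|\le\delta$, and every misallocated trader has a signal within $2\delta$ of $X$.

Let $M(r)$ count the signals within $r$ of $X$. The realized loss is at most $C\delta M(2\delta)$. Given $\omega$ and $X$, the variable $M(r)-1$ is a sum of two binomials. Their success probabilities are at most $Cr/F(X|\omega)$ and $Cr/(1-F(X|\omega))$. Since $F(X|\omega)$ has a beta distribution with both parameters of order $n$, we get $\E[M(r)^2]\le C(1+nr)^2$.

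The event $2^{-j-1}<\Phi(Z)\le2^{-j}$ has probability at most $2^{-j}$, and on it $\delta\le C2^{j/8}/n$. By the Cauchy--Schwarz inequality,
\[
\mathcal L\le\sum_{j\ge1}\frac{C2^{j/8}}n\cdot C2^{j/8}\cdot2^{-j/2}+O(n^{-7})\le\frac Cn.
\]

We turn to the price. By Lemma~\ref{lem:close}, $B_m=\beta(Z)$ is within $C\delta$ of $w(X,Z)$, and $\E\delta^2\le C/n^2$. The conditional density of $Z$ is $\asymp\ell_s(\omega)$, so Lemma~\ref{lem:post}(ii) gives $\E[(\omega-\hat\omega_Z)^2;Z\in J]\le C/n$. Thus $w(X,Z)$ is within $C/\sqrt n$ of $v(X,\omega)$ in $L^2$. The sample quantile $X$ is within $C/\sqrt n$ of $\xi(\omega)$ in $L^2$. Finally, \eqref{eq:impact} with $b'<0$ and $b>1$ gives
\[
\E[(B_m-p)^2]\le\E[B_m-B_{m+1}]\le C\,\E e(Z)+\negl\le C/n.\qedhere
\]
\end{proof}

Large markets thus admit no intermediate outcomes. Expected volume is either below a constant or of order $n$. In the second case the total loss vanishes, even though the number of traders grows.

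\section{Discussion}\label{sec:discussion}

\paragraph{Equilibria with little trade.} Theorem~\ref{thm:main} is silent when $0<V<K$. With continuous bids, this case does not arise for symmetric equilibria of large markets.

\begin{theorem}\label{thm:thin}
Let $\Delta=0$. For all large $n$, every symmetric equilibrium with $V>0$ has $V\ge K$, and hence satisfies the bounds of Theorem~\ref{thm:main}.
\end{theorem}

The proof is in Appendix~\ref{app:thin}. When many identical traders compete for a few trades, they compete away their rents. But Lemma~\ref{lem:stop} implies that these trades pair very high signals with very low ones, and somebody must collect the resulting surplus.

\paragraph{Existence.} The result of Reny and Perry fixes the grid before letting the market grow. To show that Theorem~\ref{thm:main} is not vacuous, we need grids that shrink with $n$.

\begin{theorem}\label{thm:exist}
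There are $n_0$ and $\Delta_1>0$ such that every market with $n\ge n_0$ and $0<\Delta\le\Delta_1$ has a symmetric equilibrium with $V\ge cn$.
\end{theorem}

The proof is in Appendix~\ref{app:exist}. It needs no genericity, but the equilibrium it delivers may be mixed.

\paragraph{Sharpness and open cases.} The rate for the price cannot be improved. By the van Trees inequality, no function of $n$ signals estimates $p^*(\omega)$ with mean squared error $o(1/n)$. The rate for the loss equals the benchmark for independent private values, but we do not prove a matching lower bound in our model. Our constants are not explicit. We also leave open whether equilibria with $0<V<K$ can occur in large markets when strategies are asymmetric or bids lie on a grid, and we do not prove existence for continuous bids.

\section{Conclusion}

Interdependent values force traders to learn from the price, but they do not slow the convergence of the double auction. Once expected trade passes a fixed threshold, every equilibrium sorts the relevant bids by signal with errors of order $1/n$. The allocation is then efficient at the private-value rate, and the price is as accurate, up to a constant factor, as the traders' pooled information allows. We have assumed unit demand and one-dimensional signals throughout. It would be interesting to know whether the stopping argument extends to traders who submit demand schedules.

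\appendix

\section{Extensions}

\subsection{Symmetric equilibria with little trade}\label{app:thin}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Suppose there are symmetric equilibria with $n\to\infty$ and $0<V\le K$. Here constants may also depend on $K$.

\emph{Step 1: rents are small.} Let $U(x)=\sup_bU_i(x,b)$ for a buyer $i$. This function is Lipschitz. Both $|U_i(x,b)|$ and $|\partial_xU_i(x,b)|$ are at most $CQ_i(b)$, and a buyer trades with probability $V/(n-m)$. By the envelope theorem, $\int(U+|U'|)\,dx\le CV/n$. Together with Lemma~\ref{lem:stop}(ii), this gives
\begin{equation}\label{eq:rents}
\sup_xU(x)\le CV/n,\qquad(1-x)Q_i(b)\le CV/n\quad\text{for every optimal }(x,b).
\end{equation}
By reflection, the same bounds hold for sellers, with $x$ in place of $1-x$ and the probability of selling in place of $Q_i(b)$.

\emph{Step 2: weak bids matter.} Fix a large $M$. Call a bid \emph{weak} if it trades with probability below $MV/n$, and \emph{strong} otherwise. Suppose weak bids account for $o(V)$ expected trades. By \eqref{eq:rents}, a strong bid earns at most $C/M$ times its probability of trading. So payoffs add up to at most $CV/M+o(V)$.

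On the other hand, buyers with strong bids have signals above $1-C/M$, and sellers with strong bids have signals below $C/M$. So the gains from trade are at least $(c-C/M)V-o(V)$. Payoffs add up to the gains from trade, which is a contradiction for large $M$. After passing to a subsequence and reflecting if necessary, buyers' weak bids account for at least $\epsilon V$ trades, for some fixed $\epsilon>0$. From now on constants may depend on $M$ and $\epsilon$.

\emph{Step 3: these trades come from one bid.} Choose a rank $t$ such that the number $Y$ of buyers ranked above $t$ has mean $\sqrt n$. Let $X$ now denote the number of sellers ranked below $t$. Given $\omega$, these are independent binomials, and there are at least $\min\{X,Y\}$ trades. It follows that $\E X\le CV$.

A buyer $i$ ranked below $t$ trades only if $X\ge Y_{-i}+1$. This has probability at most
\[
\E[(2^X-1)2^{-Y_{-i}}]\le CVe^{-c\sqrt n}.
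\]
So buyers ranked below $t$ account for $o(V)$ trades. Weak bids above $b=\beta(t)$ account for at most $C\sqrt n\cdot V/n=o(V)$ trades. Hence $b$ is weak and accounts for at least $\epsilon V/2$ trades. In particular, each buyer bids $b$ with probability at least $c$, and only a fraction $O(n^{-1/2})$ of $I(b)$ lies above $t$.

\emph{Step 4: it pays to outbid $b$.} Let $X'$ count the sellers bidding at most $b$, let $Y'$ count the buyers bidding above $b$, and let $S=X'-Y'$. Then $\E X'\le CV$, and exactly $S^+$ units end up with traders who bid at most $b$.

A seller $j$ who bids at most $b$ is ranked below $t$ with probability $1-o(1)$, and she then sells unless $Y\le X_{-j}$. So she sells with probability $1-o(1)$, and by Step 1 her signal is $o(1)$. Thus all but $o(V)$ of the $S^+$ units, in expectation, go to buyers who bid $b$. In particular $\E S^+\ge cV$.

Log-concavity of the binomial gives $\E[S^+|\omega]\le(1+\E[X'|\omega])\Pr(S\ge1|\omega)$, so $\Pr(S\ge1)\ge cV$. Every buyer's bid above $b$ wins with at least this probability. By \eqref{eq:rents}, buyers who bid above $b$ have signals $1-o(1)$.

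Now $\partial_\omega f(x|\omega)$ is negative for $x$ near zero and positive for $x$ near one. So every trader's probability of bidding at most $b$ is nonincreasing in $\omega$. The number of such bids is $S+n-m$. By \eqref{eq:ratio} below, $\Pr(S=j+1|\omega)/\Pr(S=j|\omega)$ is nonincreasing in $\omega$, and hence so is $\E[S\,|\,S\ge1,\omega]$.

Buyers who win with the bid $b$ pay $b$ unless all bids at $b$ win. That exception requires $X'$ to be at least the number of buyers bidding $b$, so it accounts for $o(V)$ trades. Given $\omega$, these winners have an average value of at most $v(1,\omega)-c$, since a buyer bids $b$ with probability at least $c$. Their payoffs are nonnegative in expectation, so
\[
\E\big[(v(1,\omega)-b-c)\,\E[S^+|\omega]\big]\ge-o(V).
\]
Thus $v(1,\omega)$ has mean at least $b+c-o(1)$ when the prior is weighted by $\E[S^+|\omega]$. The same is true under the weight $f(1|\omega)\Pr(S\ge1|\omega)$, which is higher in likelihood ratio.

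A buyer who bids just above $b$ pays at most her bid, and wins with conditional probability $(1+o(1))\Pr(S\ge1|\omega)$. Hence $U(1)\ge c\,\Pr(S\ge1)\ge cV$. For large $n$ this contradicts \eqref{eq:rents}.
\end{proof}

\subsection{Existence}\label{app:exist}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
It suffices to find the equilibrium for all but finitely many members of any sequence of markets with $n\to\infty$ and $0<\Delta\to0$. For a symmetric profile $\sigma$ with volume $V(\sigma)$, put
\[
\epsilon(\sigma)=n^{-1/2}\min\big\{1,\,(2-n^{-2/3}V(\sigma))^+\big\}.
\]
Let $\tilde\sigma$ be the profile in which, independently with probability $\epsilon(\sigma)$, each bid is replaced by $0$ or $1$ with equal chances.

The symmetric profiles form a convex set that is compact in the weak$^*$ topology. Interim payoffs against $\tilde\sigma$ are continuous in $\sigma$, uniformly in the signal. By the Kakutani--Fan--Glicksberg theorem, some $\sigma$ is a best reply to $\tilde\sigma$.

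The number of trades is at least the smaller of the number of buyers bidding $1$ and the number of sellers bidding $0$. So $V(\tilde\sigma)\ge c\sqrt n$ if $V(\sigma)\le n^{2/3}$. Changing one bid changes the number of trades by at most one, so $|V(\tilde\sigma)-V(\sigma)|\le\sqrt n$. In all cases $V(\tilde\sigma)\to\infty$, and the profiles $\tilde\sigma$ form an active sequence. Proposition~\ref{prop:coarse} gives $V(\tilde\sigma)\ge cn$. For large $n$ it follows that $\epsilon(\sigma)=0$, so $\sigma$ is an equilibrium.
\end{proof}

\section{Calculations for the Pivotal Posterior}\label{app:calc}

We prove Lemma~\ref{lem:post}. We use the theorem of Darroch (1964): if a sum of independent indicators has an integer mean, then that integer is a mode.

Fix $s\in J$ and drop it from the notation. Let $q_l(\omega)=\Pr(R_l>s|\omega)$ and $\theta_l=\partial_\omega\log\frac{q_l}{1-q_l}$, with $\theta_l=0$ if $q_l$ is identically zero or one. Then $|\theta_l|\le C$. By Proposition~\ref{prop:coarse}(i), for all but $o(n)$ traders, $q_l$ and its derivative are uniformly close to $1-F(x^*(s)|\omega)$ and its derivative. The signal $x^*(s)$ stays away from zero and one. So for these traders $c\le q_l\le1-c$ and $\theta_l\ge c$.

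\paragraph{Ratios of probabilities.} Let $r_j=\Pr(N=j|\omega)/\Pr(N=j-1|\omega)$, and let $r_j^{-l}$ be the same ratio without trader $l$. We only need $j$ within a bounded distance of $m$.

Choose $\eta_j$ so that $N$ has mean $j$ after all odds $q_l/(1-q_l)$ are multiplied by $e^{-\eta_j}$. This multiplies every ratio $r$ by $e^{-\eta_j}$, so Darroch's theorem gives $\eta_j\le\log r_j\le\eta_{j-1}$. Since $c\le q_l\le1-c$ for all but $o(n)$ traders, $\eta_j$ is bounded. For bounded $\eta$, the derivative of the mean with respect to $-\eta$ is the variance, which is $\asymp n$. Hence
\begin{equation}\label{eq:darroch}
r_j\asymp1,\qquad1\le\frac{r_j}{r_{j+1}}\le1+\frac Cn,\qquad|\log r_m|\le C\,\frac{|\mu_s(\omega)-m|+1}n.
\end{equation}
The same bounds hold with up to three traders removed. Conditioning on trader $l$ shows that $r_j$ lies between $r_j^{-l}$ and $r_{j-1}^{-l}$. So $r_j^{-l}=r_j(1+O(1/n))$.

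Let $\gamma_l(j)=\Pr(R_l>s\,|\,N=j,\omega)=q_l/(q_l+(1-q_l)r_j^{-l})$. Differentiation gives
\begin{equation}\label{eq:ratio}
\partial_\omega\log\Pr(N=j|\omega)=\sum_l\theta_l(\gamma_l(j)-q_l),\qquad
\partial_\omega\log r_j=\sum_l\theta_l\big(\gamma_l(j)-\gamma_l(j-1)\big).
\end{equation}
For any sum of independent indicators, the weights $\gamma_l(j)-\gamma_l(j-1)$ add up to one and are nonnegative by log-concavity. Here each is at most $C/n$ by \eqref{eq:darroch}. Therefore $\partial_\omega\log r_j\asymp1$, and likewise with up to two traders removed.

Thus these ratios are tilts. So is $\ell/\Pr(N_{-l}=m-1|\omega)=q_l+(1-q_l)r_m^{-l}$. Iterating proves part (i).

\paragraph{Concentration.} By the first identity in \eqref{eq:ratio},
\[
\partial_\omega\log\ell=\sum_l\frac{\theta_lq_l(1-q_l)}{q_l+(1-q_l)r_m^{-l}}\,(1-r_m^{-l})=-A(\omega)(r_m-1)+O(1),\qquad A\asymp n.
\]
Let $\hat\omega$ minimize $|\log r_m|$ over $[0,1]$, and write $d=\omega-\hat\omega$. Since $\partial_\omega\log r_m\asymp1$, we have $d\,(r_m-1)\ge cd^2$, whether or not $\hat\omega$ is an endpoint. So $d\,\partial_\omega\log\ell\le-cnd^2+C|d|$.

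For $j=1,3$, the integral of $\partial_\omega(d^j\ell)$ over $[0,1]$ is nonnegative. Hence
\[
cn\int d^{j+1}\ell\le j\int d^{j-1}\ell+C\int|d|^j\ell.
\]
Since $g\asymp1$, this yields $\int d^2\,d\Pi\le C/n$ and $\int d^4\,d\Pi\le C/n^2$. The first bound is part (ii).

\paragraph{Dependence on the rank.} For almost every $s$,
\[
\psi(\omega):=\partial_s\log\ell_s(\omega)=\sum_la_l(\omega)\,(r_m^{-l}-1),\qquad
a_l=\frac{\phi_l(s|\omega)\Pr(N_{-l}=m-1|\omega)}{\ell_s(\omega)}.
\]
Each $a_l$ is a multiple of a tilt, and $\sum_la_l\asymp1$. So $\psi$ is $C$-Lipschitz.

Because $s\in J$, \eqref{eq:darroch} gives $r_m(\hat\omega)=1+o(1)$. Hence $|\psi|\le C|d|+o(1)$, and $\partial_s\log\pi=\int\psi\,d\Pi=o(1)$. Moreover,
\[
\partial_\omega\psi\ge\sum_la_l\big(c-C|r_m^{-l}-1|\big),
\]
which is nonnegative when $|d|\le c_1$, for some constant $c_1>0$.

For independent draws $\omega,\omega'$ from $\Pi$,
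\[
\partial_sw(x,s)=\tfrac12\,\E\big[(v(x,\omega)-v(x,\omega'))(\psi(\omega)-\psi(\omega'))\big].
\]
This is at most $C/n$ by part (ii). The integrand is nonnegative if $|d|,|d'|\le c_1$, and otherwise it is at least $-C(d^4+d'^4)$. So $\partial_sw\ge-C/n^2$, which proves part (iii).

Finally, an inner rank is within $Cn^{0.65}$ of a rank $s_0$ at which $\mu_{s_0}(\omega_0)=m$ for some $\omega_0$. By Darroch's theorem, $\ell_{s_0}(\omega_0)\ge1/(n+1)$. By \eqref{eq:ratio}, $\log\ell_{s_0}$ is $Cn$-Lipschitz in $\omega$. So $\pi(s_0)\ge c/n^2$, and part (iv) follows from $\partial_s\log\pi=o(1)$. \qed

\end{document}
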